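\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sg}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}
\title[Sharp $L^2$ estimates on degenerating projective manifolds]
{Sharp $L^2$ estimates for $\overline\partial$ on projective manifolds acquiring general singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_s\subset\mathbb{CP}^N$ be a one-parameter family of projective manifolds, with the Fubini--Study metric, whose limit $X_0$ has arbitrary singularities. We prove that in every bidegree a $\dbar$-exact form $f$ on $X_s$ has a primitive $u$ with $\|u\|^2\le C\log(1/|s|)\,\|f\|^2$. Each nonzero eigenvalue of the Hodge Laplacian either stays away from zero or is asymptotic to a constant times $1/\log(1/|s|)$. The weight spectral sequence of the nearby cycles gives the number of small eigenvalues and the constants.
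\end{abstract}
\maketitle

\section{Introduction}

\noindent The subject of this paper is the effect of singularities on $L^2$ estimates for the Cauchy--Riemann operator. \O vrelid and Vassiliadou \cite{OV} studied the regular part of an arbitrary projective variety with the Fubini--Study metric. They solved $\dbar u=f$ in $L^2$ for all $f$ in a subspace of finite codimension of the closed $(p,1)$-forms. For $(n,q)$-forms this had been done by Pardon and Stern \cite{PS}. On a projective manifold Hodge theory gives such a statement in every bidegree, but says nothing about the constant in the estimate. We determine how that constant behaves while the manifold acquires singularities of any kind.

\medskip
\noindent Write $\PP=\mathbb{CP}^N$ and let $\mathbb D$ be the unit disc. Let $\cX\subset\PP\times\mathbb D$ be an analytic set which is the closure of its part over $\mathbb D\setminus\{0\}$. We assume that this part is a smooth family of manifolds $X_s$ of pure dimension $n\ge1$. Nothing is assumed at $s=0$: the total space may be singular, and $X_0$ may be reducible, non-reduced and singular along sets of any dimension. Each $X_s$ carries the restriction of the Fubini--Study form $\omega$. Let $h^{p,q}$ be its Hodge numbers and $Z^{p,q}_{(2)}(X_s)$ the space of its $\dbar$-closed $(p,q)$-forms of class $L^2$. We put
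\[
s=e^{2\pi i\tau},\qquad 0\le\operatorname{Re}\tau<1,\qquad T=\operatorname{Im}\tau=\frac1{2\pi}\log\frac1{|s|}.
\]

The answer is expressed through a standard object of Hodge theory. Let $\Psi$ be the complex of nearby cycles. After replacing $s$ by a root of $s$, which keeps the fibres and rescales $T$, we assume that its monodromy is unipotent. Let $\cN$ be the logarithm of the monodromy and $W$ the monodromy filtration of $\Psi$, centred at $0$. The first page of the weight spectral sequence is the finite dimensional complex
\[
E^m=\bigoplus_kH^m(\PP,\gr^W_k\Psi),\qquad d_1:E^m\to E^{m+1}.
\]
It carries a Hodge filtration $F$. For a semistable family it is Steenbrink's complex \cite{St}, made of the cohomology of the intersections of components of $X_0$. Set
\[
e^{p,q}=\dim\gr_F^pE^{p+q},\qquad
r^{p,q}=\operatorname{rank}\bigl(d_1:\gr_F^pE^{p+q-1}\to\gr^p_FE^{p+q}\bigr).
\]

\begin{theorem}\label{thm:A}
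There is a constant $C$ such that the following holds for $0<|s|\le\frac12$, $0\le p\le n$ and $1\le q\le n$.

\smallskip
\noindent i) For every $\dbar$-exact $f\in Z^{p,q}_{(2)}(X_s)$ the equation $\dbar u=f$ has a solution with
\[
\|u\|^2\le C\,\log(1/|s|)\,\|f\|^2 .
\]
The best constant in front of $\|f\|^2$ is asymptotic to a positive multiple of $\log(1/|s|)$ if $r^{p,q}>0$, and is bounded if $r^{p,q}=0$.

\smallskip
\noindent ii) On a closed subspace of $Z^{p,q}_{(2)}(X_s)$ of codimension $h^{p,q}+r^{p,q}$ there are solutions with $\|u\|\le C\|f\|$. No smaller codimension allows a constant independent of $s$.
\end{theorem}

\noindent We deduce this from the exact asymptotics of the small eigenvalues, which is our main result. As we shall see, the filtration $e^{i\cN}F$ makes $E^m$ a pure Hodge structure $\bigoplus_{p+q=m}E^{p,q}$. Together with Poincar\'e duality and the class of $\omega$, it defines an inner product on $E$ by the usual Hodge--Riemann formula (\ref{eq:weil}).

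\begin{theorem}\label{thm:B}
Let $\lambda_1(s)\le\lambda_2(s)\le\cdots$ be the eigenvalues of $dd^*+d^*d$ on the $(p,q)$-forms of $X_s$, so that the first $h^{p,q}$ of them vanish.

\smallskip
\noindent i) If $j>e^{p,q}$, then $\liminf_{s\to0}\lambda_j(s)>0$.

\smallskip
\noindent ii) If $h^{p,q}<j\le e^{p,q}$, then $T\lambda_j(s)$ has a finite positive limit as $s\to0$. These limits are the nonzero eigenvalues of $d_1d_1^*+d_1^*d_1$ on $E^{p,q}$.
\end{theorem}

\noindent The closest earlier results concern functions. Gromov \cite{G2} and Li and Tian \cite{LT} estimated the eigenvalues of algebraic varieties, and Yoshikawa \cite{Y} proved that the spectrum is continuous under degeneration. Dai and Yoshikawa \cite{DY} showed that the small eigenvalues have order $1/\log(1/|s|)$ for degenerations of curves with reduced fibre. Cao \cite{Cao} extended this to functions on degenerating K\"ahler manifolds of any dimension. We know of no earlier determination of the number or the order of the small eigenvalues on forms of general bidegree. Theorem \ref{thm:B} has two analogues in other settings: Burger's description of the small eigenvalues of hyperbolic surfaces by a graph Laplacian \cite{Bu}, and the appearance of the Leray spectral sequence in adiabatic limits \cite{MM}.

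\medskip
\noindent Our proof uses no local model of the metric. For a sequence $s_\nu\to0$, the bounded sequences of forms on the $X_{s_\nu}$ make up a complex of sheaves $\cL$ on $\PP$. Mostowski's Lipschitz stratifications and the Donnelly--Fefferman estimate show that $\cL$ is a perverse subsheaf of $\Psi$, once scalars are extended. Such a subsheaf is determined by its image under an exact faithful functor. We use the anti-invariant cohomology of a branched double cover of $\PP$. It lies in the middle degree, where the $L^2$ norm of a class is its Hodge norm and does not depend on the metric. Schmid's theorem then identifies $\cL$.

Several of these ingredients have known sources. The Donnelly--Fefferman estimate was applied to singular spaces by Ohsawa \cite{O}. The relevance of Lipschitz stratifications to the constructibility of $L^2$ complexes is pointed out in \cite{SZ}. The cohomology of cyclic covers is used as in Esnault and Viehweg \cite{EV}.

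\medskip
\noindent The same argument gives a local form of Schmid's norm estimate. It shows that the weight filtration of $\Psi$ is a filtration by growth of $L^2$ norms.

\begin{theorem}\label{thm:C}
Let $x\in X_0$ and let $B$ be a sufficiently small ball centred at $x$. Let $c\in H^m(\Psi_x)$ be nonzero, and let $c(\tau)$ be the corresponding class on the Milnor fibre $X_s\cap B$. Let $k$ be the least integer such that $c$ comes from $H^m((W_k\Psi)_x)$. Then, for some $C$ and all small $s$,
\[
C^{-1}T^k\le\inf\Bigl\{\int_{X_s\cap B}|u|^2\,dV:\ du=0,\ [u]=c(\tau)\Bigr\}\le C\,T^k .
\]
\end{theorem}

\noindent Section 2 recalls what we need from Hodge theory and constructs uniform bi-Lipschitz product decompositions of the $X_s$. Section 3 contains the local $L^2$ estimates. The complex $\cL$ is introduced in Section 4 and computed in Section 5. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section 6, and Theorem \ref{thm:C} in Section 7. Section 8 makes the result explicit for isolated singularities.

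\section{Some geometric facts about degenerations}

\subsection{Perverse sheaves and nearby cycles}
We consider bounded complexes $P$ of sheaves of modules over a $\C$-algebra. Such a complex on $\PP$ is \emph{weakly constructible} if its cohomology sheaves are locally constant on the strata of an algebraic stratification. No finiteness is required of the stalks. For all small balls $B$ centred at $x$ one then has
\begin{equation}\label{eq:cone}
H^k(P_x)=H^k(B,P)=H^k(\overline B,P),\qquad H^k_{\{x\}}(P)=H^k_c(B,P).
\end{equation}
We shift the usual convention by $n$, and call a weakly constructible $P$ \emph{perverse} if
\begin{equation}\label{eq:perv}
\dim\{x:H^k(P_x)\ne0\}\le n-k,\qquad\dim\{x:H^k_{\{x\}}(P)\ne0\}\le k-n
\end{equation}
for all $k$. Perverse complexes form an abelian category, whose short exact sequences are the distinguished triangles with perverse terms. Forgetting the module structure is exact and faithful. On a Stein manifold $U$ a perverse complex satisfies Artin's vanishing theorem:
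\begin{equation}\label{eq:artin}
H^k(U,P)=0\quad(k>n),\qquad H^k_c(U,P)=0\quad(k<n).
\end{equation}
For these facts see \cite[\S2.1]{BBD} and \cite[Chapters VIII and X]{KS}.

Let $\cX_{\mathbb H}$ be the pull-back of the family to the upper half-plane of the variable $\tau$. The complex $\Psi$ is the derived direct image of $\C$ under $\cX_{\mathbb H}\to\PP\times\mathbb D$, restricted to $\PP\times\{0\}$. Its hypercohomology is that of $X_s$. By the Milnor--L\^e fibration theorem, $H^m(\Psi_x)=H^m(X_s\cap B)$ when $B$ is small and $|s|$ is much smaller. It is a perverse complex of finite length. The filtration $W$ is the unique finite one with $\cN W_k\subset W_{k-2}$ for which $\cN^k:\gr_k^W\to\gr^W_{-k}$ is an isomorphism for $k\ge0$. We put
\[
G=\bigoplus_k\gr_k^W\Psi,\qquad\text{so that}\qquad E=H^*(\PP,G).
\]

We use the following results of Saito \cite{S1,S2}. The complex $\Psi$ underlies a mixed Hodge module whose weight filtration is a shift of $W$, and $\cN$ has type $(-1,-1)$. Each $\gr^W_k\Psi$ is polarizable, hence semisimple, and $H^m(\PP,\gr_k^W\Psi)$ is pure of weight $m+k$. Consequently
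\begin{equation}\label{eq:E2}
d_r=0\quad\text{for }r\ge2
\end{equation}
in the spectral sequence of $W$. The usual functors and the specialization map to nearby cycles lift to mixed Hodge modules. Nearby cycles commute with projective direct images, and for a variation on a punctured disc they give Schmid's limit mixed Hodge structure.

\subsection{Hodge norms}
Consider a polarized variation of Hodge structure on a punctured disc, with unipotent monodromy $e^{\cN}$. Let $H$ be its space of multivalued flat sections, $W$ the monodromy filtration centred at $0$, and $F$ the limit Hodge filtration. Choose a real splitting $H\cong\gr^WH$, and let $\theta_T$ multiply $\gr^W_kH$ by $T^{k/2}$.

\begin{theorem}[Schmid]\label{thm:schmid}
As $T\to\infty$, the polarized Hodge structure of $H$ at $\tau$, transported by $\theta_T$, converges to a polarized Hodge structure on $\gr^WH$. Its Hodge filtration is $e^{i\cN}F$, where $\cN$ and $F$ are induced on $\gr^WH$. Its polarization is the induced pairing between the $\gr^W_k$ and the $\gr^W_{-k}$.
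\end{theorem}

\begin{proof}
By the nilpotent orbit theorem \cite{Sc}, the Hodge filtration at $\tau$ is $e^{\tau\cN}F(s)$, with $F(s)$ holomorphic at $0$ and $F(0)=F$. The operator $\theta_T\tau\cN\theta_T^{-1}$ tends to the graded part of $i\cN$. The filtration $\theta_TF(s)$ and the transported pairing tend to their graded parts. The limit is polarized by \cite[Theorem 6.16]{Sc}; see also \cite[\S3]{CKS}.
\end{proof}

\noindent In particular, the Hodge norm of $v\in H$ at $\tau$ is uniformly comparable to $|\theta_Tv|$.

\subsection{Uniform product decompositions}
From now on we fix a sequence $s_\nu\to0$, $s_\nu\ne0$, and write $X_\nu,\tau_\nu,T_\nu$. We also fix a non-principal ultrafilter on $\mathbb N$. Limits in $\nu$, and the words ``almost all $\nu$'', refer to this ultrafilter.

We need the following consequence of the existence of Lipschitz stratifications \cite{Mo}, in the form of the extension property for vector fields \cite{Pa}.

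\begin{theorem}[Mostowski]\label{thm:most}
Let $\cC$ be a complex analytic germ of dimension $n+1$ at the origin of $\C^{N+1}$. There are analytic subgerms $\{0\}=\cC^0\subset\dots\subset\cC^{n+1}=\cC$ and a constant $C$ with the following properties. Each stratum $\cC^j\setminus\cC^{j-1}$ is empty or smooth of pure dimension $j$. If $j\ge1$, a vector $v$ tangent to this stratum at a point $q$ extends to a vector field on $\cC$ which is tangent to all strata and has Lipschitz constant at most $C|v|/\operatorname{dist}(q,\cC^{j-1})$.
\end{theorem}

\noindent Applied to $\cX$ itself, this would give vector fields that need not preserve the fibres. We therefore apply it to a set in which $X_s$ has been shrunk to size $|s|$.

\begin{proposition}\label{prop:product}
In each standard affine chart $\C^N$ of $\PP$ there are algebraic sets
\[
\emptyset=Z^{-1}\subset Z^0\subset\dots\subset Z^n=X_0\cap\C^N,\qquad\dim Z^j\le j,
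\]
independent of the sequence, with the following property. Let $x\in Z^j\setminus Z^{j-1}$. There are an open cube $I$ centred at $0\in\mathbb R^{2j}$, a ball $B$ centred at $x$ in a complex affine subspace of codimension $j$, and, for almost all $\nu$, uniformly bi-Lipschitz open embeddings $\Phi_\nu:I\times B\to\C^N$ such that

\smallskip
\noindent i) $\Phi_\nu(0,y)=y$, and $Y_\nu=X_\nu\cap B$ is a submanifold of dimension $n-j$;

\noindent ii) $\Phi_\nu^{-1}(X_\nu)=I\times Y_\nu$;

\noindent iii) the uniform limit $\Phi$ of the $\Phi_\nu$ satisfies $\Phi^{-1}(Z^j)=I\times\{x\}$.
\end{proposition}

\begin{proof}
Let $\cC$ be the germ at $0$ of the closure of
\[
\{(s,sy):\ s\ne0,\ y\in X_s\cap\C^N\}\subset\C^{N+1}.
\]
It is analytic, because near $s=0$ the equations of $\cX$ can be taken to be homogeneous polynomials with coefficients holomorphic in $s$. Take the $\cC^j$ of Theorem \ref{thm:most}, and put $Z^j_s=\{y:(s,sy)\in\cC^{j+1}\}$ for $s\neq0$. Let $Z^j$ be the set of $y$ such that $(1,y)$ lies in the tangent cone of $\cC^{j+1}$. It is algebraic of dimension at most $j$, and it is the central fibre of the closure of the family $Z^j_s$. The function $s$ is open on this closure. Hence every point of $Z^j$ is a limit of points of $Z^j_{s_\nu}$, and conversely.

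Let $x\in Z^j\setminus Z^{j-1}$, and choose $x_\nu\in Z^j_{s_\nu}$ tending to $x$. We dilate $\cC$ by the factor $1/s_\nu$, so that its slice $z_0=1$ becomes $X_\nu$. For large $\nu$ a fixed neighbourhood of $(1,x)$ does not meet $s_\nu^{-1}\cC^j$. Theorem \ref{thm:most} therefore gives $2j+2$ uniformly Lipschitz vector fields on $s_\nu^{-1}\cC$, tangent to the strata, whose values at $(1,x_\nu)$ form an orthonormal real basis of the tangent space $\Theta_\nu$ of $s_\nu^{-1}\cC^{j+1}$.

By Whitney's theorem on limits of secants and tangents \cite{W}, the space $\Theta=\lim\Theta_\nu$ contains the vector $(1,x)$. So $z_0$ does not vanish identically on $\Theta$, and there is a linear map $\pi:\C^N\to\C^j$ such that $(z_0,\pi)$ is an isomorphism on $\Theta$. On a fixed neighbourhood of $(1,x)$, the images of our fields under $(z_0,\pi)$ form a uniformly invertible matrix. Multiplying by its inverse, we obtain uniformly Lipschitz lifts of the real coordinate fields of $\C\times\C^j$. The lifts of the last $2j$ of them annihilate $z_0$. They are thus tangent to $X_\nu$ and to $Z^j_{s_\nu}$, and $\pi$ is a submersion on both sets near $x$.

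Extend these $2j$ fields to uniformly Lipschitz fields on a neighbourhood of $x$ in $\C^N$, with the same images under $\pi$. Let $B$ be a small ball in $\pi^{-1}(\pi(x))$. Define $\Phi_\nu(t,y)$ by following their flows in turn, from $y$, for times $t_1,\dots,t_{2j}$. The inverse map is obtained by reading $t$ from $\pi$ and running the flows backwards. By Gronwall's lemma both maps are uniformly Lipschitz. The flows preserve $X_\nu$ and $Z^j_{s_\nu}$. This gives i) and ii), and in the limit $\Phi^{-1}(Z^j)=I\times(Z^j\cap B)$. Since $\dim Z^j\le j$, the analytic set $Z^j\cap B$ is discrete. Shrinking $B$ gives iii).
\end{proof}

\section{$L^2$-solvability for $d$ in a ball}

\noindent Let $B_r$ be the ball of radius $r$ about the origin of a complex Euclidean space. The point of the next lemma is that its constant does not depend on $Y$.

\begin{lemma}\label{lem:ball}
Let $Y$ be a closed complex submanifold of $B_2$ of pure dimension $m$, and let $f$ be a closed $k$-form on $Y$ of class $L^2$ for the Euclidean metric. The following holds with $C$ depending only on $m$.

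\smallskip
\noindent a) If $k>m$, then $f=du$ on $Y\cap B_1$, where $u$ is locally in $L^2$ and $\|u\|_{Y\cap B_{1/2}}\le C\|f\|_{Y\cap B_1}$.

\smallskip
\noindent b) Let $k\le m$, and let $f$ have compact support in $B_{1/2}$. If $k=m$, assume that $f=dw$ for an $L^2$ form $w$ with compact support in $B_{1/2}$. Then $f=du$ on $Y$, where $u$ is supported in $\overline B_1$ and $\|u\|\le C\|f\|$.
\end{lemma}

\begin{proof}
We may assume $m>0$. Put $\rho=1-|z|^2$ and $\omega'=-i\partial\dbar\log\rho$. This K\"ahler metric is complete on $Y\cap B_1$, and $|\partial\log\rho|_{\omega'}\le1$. The estimate of Donnelly and Fefferman \cite{DF}, in the form \cite[Theorem 1.4.A]{G1}, says that the Laplacian of such a metric is bounded below, in every degree other than $m$, by a positive constant depending only on $m$. Hence a closed form $f\in L^2(\omega')$ of degree $k>m$ has a primitive with $\|u\|_{\omega'}\le C\|f\|_{\omega'}$.

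With respect to $i\partial\dbar|z|^2$, the form $\omega'$ has on each tangent space of $Y$ the eigenvalue $\rho^{-1}$ with multiplicity $m-1$, and one further eigenvalue $\mu\in[\rho^{-1},\rho^{-2}]$. For a monomial of degree $k$ in an eigenbasis, passing to $\omega'$ multiplies $|\cdot|^2dV$ by $\rho^{k-m}(\rho\mu)^a$, with $a\in\{-1,0,1\}$. This is at most $\rho^{k-m-1}\le1$. Since the two metrics are comparable on $B_{1/2}$, part a) follows.

For b), let $v$ be a smooth compactly supported form of degree $2m-k$ on $Y$. By a), we have $dv=dv'$ on $Y\cap B_1$ with $\|v'\|_{Y\cap B_{1/2}}\le C\|dv\|_{Y\cap B_1}$. We claim that $\int f\wedge(v-v')=0$. For $k=m$ this holds because $f=dw$. For $k<m$ it holds because a closed form of degree greater than $m$ on the Stein manifold $Y\cap B_1$ is exact. Therefore
\[
\Bigl|\int_Yf\wedge v\Bigr|\le C\,\|f\|\,\|dv\|_{Y\cap B_1}.
\]
The Riesz theorem gives a form $u$ on $Y\cap B_1$ with $\|u\|\le C\|f\|$ and $\int f\wedge v=(-1)^k\int u\wedge dv$ for all $v$. Its extension by zero is the required solution.
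\end{proof}

\section{The complex of bounded sequences of forms}

\subsection{Definitions}
Let $K$ be the ring of sequences of complex numbers, two sequences being identified if they agree for almost all $\nu$. It is a field. The bounded sequences form a valuation ring $R$ with fraction field $K$. Its maximal ideal $\mathfrak m$ consists of the sequences with limit $0$, and $R/\mathfrak m=\C$. Torsion-free $R$-modules are flat. We put
\[
\epsilon=(T_\nu^{-1/2})\in\mathfrak m .
\]

For an open set $O\subset\PP$, consider the sequences $(u_\nu)$ of forms on $X_\nu\cap O$ such that $\|u_\nu\|+\|du_\nu\|$ is bounded, with the same identification. Here $d$ is taken in the sense of distributions. Let $\cL$ be the associated complex of sheaves on $\PP$. It consists of flat $R$-modules. It is also a differential module over the smooth forms of $\PP$, so its terms are soft. Its sections over a compact set are the bounded sequences defined on some neighbourhood of that set. The same definition applies to any sequence of closed submanifolds of a fixed manifold.

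The complex $\cL_K=\cL\otimes_RK$ is obtained by dropping the boundedness condition. The complex $\overline\cL=\cL/\mathfrak m\cL$ is obtained by neglecting the sequences for which $\|u_\nu\|+\|du_\nu\|\to0$ locally.

Represent $\Psi$ by smooth forms on $\cX_{\mathbb H}$. Restricting them to the fibres over the $\tau_\nu$ gives a map
\begin{equation}\label{eq:generic}
\Psi\otimes_\C K\longrightarrow\cL_K .
\end{equation}
It is a quasi-isomorphism. Indeed, $H^m((\cL_K)_x)$ is the direct limit, over small balls $B$, of the spaces of sequences of classes in $H^m(X_\nu\cap B)$. For each $B$ and all large $\nu$, this group is the finite dimensional space $H^m(\Psi_x)$.

\subsection{Perversity}

\begin{proposition}\label{prop:perverse}
The complexes $\cL$ and $\cL_K/\cL$ are perverse. Thus $\cL$ is a subobject of $\Psi\otimes K$ in the category of perverse complexes of $R$-modules.
\end{proposition}

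\begin{proof}
Let $x\in Z^j\setminus Z^{j-1}$, and use the notation of Proposition \ref{prop:product}. Let $\cL_Y$ be the complex on $B$ defined by the $Y_\nu$, and $\cL_{I\times Y}$ the complex on $I\times B$ defined by the $I\times Y_\nu$. Pull-back by a bi-Lipschitz map commutes with $d$, and changes $L^2$ norms by a factor controlled by the bi-Lipschitz constant \cite{GKS}. Since $\Phi_\nu\to\Phi$ uniformly, the maps $\Phi_\nu^*$ give an isomorphism $\Phi^{-1}\cL\cong\cL_{I\times Y}$.

For a cube $I'$ and any Riemannian manifold $Y'$, pull-back from $Y'$ to $I'\times Y'$ is a homotopy equivalence of $L^2$ complexes \cite{Ch}. The homotopy integrates in one coordinate of $I'$ at a time and averages over the base point, so its norm does not depend on $Y'$. With $\mathrm{pr}:I\times B\to B$ the projection, we obtain a quasi-isomorphism
\begin{equation}\label{eq:slice}
\mathrm{pr}^{-1}\cL_Y\simeq\Phi^{-1}\cL .
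\end{equation}
By Proposition \ref{prop:product} iii), the cohomology sheaves of $\cL$ are locally constant on $Z^j\setminus Z^{j-1}$. They vanish off $X_0$. So $\cL$ is weakly constructible, and so is $\cL_Y\simeq\cL|_B$.

Put $m=n-j$. By Lemma \ref{lem:ball} a), applied on small balls, a bounded sequence of closed forms of degree $k>m$ on the $Y_\nu$ has a bounded sequence of primitives near $x$. Hence $H^k((\cL_Y)_x)=0$ for $k>m$. By Lemma \ref{lem:ball} b) and (\ref{eq:cone}), the group $H^k_{\{x\}}(\cL_Y)$ vanishes for $k<m$, and for $k=m$ it injects into $H^m_{\{x\}}(\cL_Y\otimes K)$.

Under (\ref{eq:slice}) stalks are unchanged, and cohomology supported at a point is shifted by $2j$. Thus
\[
H^k(\cL_x)=0\quad(k>n-j),\qquad H^k_{\{x\}}(\cL)=0\quad(k<n+j),
\]
and $H^{n+j}_{\{x\}}(\cL)\to H^{n+j}_{\{x\}}(\cL_K)$ is injective. The two vanishing statements hold for $\cL_K$ as well. By the long exact sequences they hold for $\cL_K/\cL$. This proves (\ref{eq:perv}).
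\end{proof}

\subsection{The expected answer}
Represent $(\Psi,W)$ by a filtered complex of sheaves \cite[\S3.1]{BBD}. Put $A=\C[\epsilon]\subset R$, a polynomial ring, and form the Rees complexes
\[
\Psi_A=\sum_kW_k\Psi\otimes\epsilon^kA,\qquad
\Psi_R=\Psi_A\otimes_AR=\sum_kW_k\Psi\otimes\epsilon^kR\ \subset\ \Psi\otimes K .
\]
The filtration $W$ induces filtrations on $\Psi_R$ and on $(\Psi\otimes K)/\Psi_R$, with graded pieces $\gr_k^W\Psi\otimes\epsilon^kR$ and $\gr^W_k\Psi\otimes(K/\epsilon^kR)$. These are perverse. So $\Psi_R$ is a second perverse subobject of $\Psi\otimes K$. Its reduction modulo $\mathfrak m$ is $G$.

\begin{theorem}\label{thm:sheaf}
The subobjects $\cL$ and $\Psi_R$ of $\Psi\otimes K$ are equal.
\end{theorem}

\noindent In other words, in the derived category of sheaves of $R$-modules there is a unique isomorphism $\cL\cong\Psi_R$ compatible with (\ref{eq:generic}). It induces $\overline\cL\cong G$. The proof occupies the next section.

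\section{Comparison between $L^2$-norms and Hodge norms}

\subsection{Double covers}
Fix a Whitney stratification of a neighbourhood of $\PP\times\{0\}$ in $\PP\times\mathbb D$ which satisfies Thom's condition for the function $s$. We require that $\cX$, $\PP\times\{0\}$ and the sets $Z^j$ of all the charts be unions of strata. All perverse complexes below are weakly constructible for the strata in $\PP\times\{0\}$.

Call a smooth hypersurface $D\subset\PP$ of even degree \emph{admissible} if it is transversal to these strata. A general hypersurface of any even degree is admissible. Let $\widetilde\PP\to\PP$ be the double cover branched along an admissible $D$, and let $\Sg$ be the corresponding sign local system on the affine manifold $U=\PP\setminus D$. For small $s\ne0$ the hypersurface $D$ is transversal to $X_s$, so the preimage $\widetilde X_s$ of $X_s$ is smooth. We denote anti-invariant parts by a minus sign.

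Near a point of $D$, Thom's isotopy lemma identifies the stratified space with the product of its trace on $D$ and a disc, the coordinate of the disc being an equation of $D$. A punctured disc has no cohomology with coefficients in $\Sg$. So for a perverse $P$ the derived direct image of $P\otimes\Sg$ from $U$ to $\PP$ has zero stalks on $D$, and
\[
H^*_c(U,P\otimes\Sg)=H^*(\widetilde\PP,P)^-=H^*(U,P\otimes\Sg).
\]
By (\ref{eq:artin}) these groups vanish except in degree $n$. We denote the remaining one by $M_D(P)$. The functor $M_D$ is exact, and it commutes with tensoring by vector spaces.

The same product decomposition, taken in $\PP\times\mathbb D$, shows that the anti-invariant nearby cycles of the family $\widetilde X_s$ have zero stalks on $D$. Therefore $M_D(\Psi)$ is the space of multivalued flat sections of the variation
\[
H_s=H^n(\widetilde X_s,\C)^- ,
\]
with its limit mixed Hodge structure. Since $M_D$ is exact, it carries $W$ to the monodromy filtration of this variation.

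The anti-invariant cohomology of $\widetilde X_s$ also vanishes outside degree $n$, by (\ref{eq:artin}). Hence every class in $H_s$ is primitive for every invariant K\"ahler form on $\widetilde\PP$. The $L^2$ norm of its harmonic representative is then its Hodge norm, whichever such form is used.

\begin{lemma}\label{lem:same}
For every admissible $D$ the submodules $M_D(\cL)$ and $M_D(\Psi_R)$ of $M_D(\Psi)\otimes K$ coincide. Both consist of the sequences of classes in $H_{s_\nu}$ with bounded Hodge norm.
\end{lemma}

\begin{proof}
Fix an invariant K\"ahler form on $\widetilde\PP$. Over a compact subset of $U$ it is comparable to $\omega$. An element of $H^n_c(U,\cL\otimes\Sg)$ is represented by a bounded sequence of closed anti-invariant forms, supported over a fixed compact subset of $U$. The harmonic representatives have smaller norm, so the classes have bounded Hodge norm. Conversely, given classes of bounded Hodge norm, their harmonic representatives restrict to a cocycle of $\cL\otimes\Sg$ on $U$. This cocycle defines an element of $H^n(U,\cL\otimes\Sg)=M_D(\cL)$ with the given image.

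On the other hand, $M_D(\Psi_R)=\sum_kW_kM_D(\Psi)\otimes\epsilon^kR$. This is the set of sequences $(v_\nu)$ such that $\theta_{T_\nu}v_\nu$ is bounded. Now apply Theorem \ref{thm:schmid}.
\end{proof}

\begin{lemma}\label{lem:faithful}
If $D$ is general of sufficiently large even degree, then $M_D(P)\ne0$ for every nonzero subquotient $P$ of $\Psi\otimes K$.
\end{lemma}

\begin{proof}
Let $S$ be one of the finitely many simple constituents of $\Psi$, and let $Z$ be its support. Up to sign, $\dim M_D(S)$ is the Euler characteristic $\chi_c(U,S\otimes\Sg)$. It depends only on the constructible function $x\mapsto\chi(S_x)$. This function is an integral combination of direct images of the function $1$ under resolutions $\sigma_i:Y_i\to Z_i$ of distinct irreducible subvarieties $Z_i\subset Z$, and the coefficient of $Z$ is not zero. If $D$ is general of degree $a$, Bertini's theorem and adjunction give
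\[
\chi_c\bigl(Y_i\setminus\sigma_i^{-1}D\bigr)=\int_{Y_i}\frac{c(Y_i)}{1+a\,\sigma_i^*c_1(\mathcal O(1))}.
\]
This is a polynomial in $a$ of degree exactly $\dim Z_i$. Hence $M_D(S)\neq0$ for all constituents $S$ when $a$ is large.

We now forget the $R$-module structure. A composition series of $\Psi$ shows that $P$ has a nonzero subquotient $P'$ which is also a subquotient of some $S\otimes K$. The complex $S$ is the intermediate extension of an irreducible local system $\mathcal V$ on a stratum. For any vector space $J$, the complex $S\otimes J$ satisfies the same strict support conditions. So it has no nonzero subobject or quotient that vanishes on this stratum.

A subobject $P_1$ of $S\otimes K$ restricts on the stratum to $\mathcal V\otimes J$ for a subspace $J\subset K$, by Schur's lemma. Its image in $S\otimes(K/J)$ is therefore zero, and then so is $(S\otimes J)/P_1$. Thus $P_1=S\otimes J$. It follows that $P'\cong S\otimes J'$ with $J'\ne0$, and $M_D(P')\ne0$. By exactness $M_D(P)\ne0$.
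\end{proof}

\subsection{Conclusion of proof of Theorem \ref{thm:sheaf}}
Choose $D$ as in Lemma \ref{lem:faithful}, and let $P$ be the sum of the subobjects $\cL$ and $\Psi_R$. By Lemma \ref{lem:same} and exactness, $M_D$ vanishes on $P/\cL$ and on $P/\Psi_R$. Both quotients are therefore zero.\hfill$\square$

\medskip
\noindent By Theorem \ref{thm:schmid}, the space $M_D(G)=\gr^WM_D(\Psi)$ is a polarized Hodge structure with filtration $e^{i\cN}F$. We give it the corresponding Hodge norm.

\begin{corollary}\label{cor:reduction}
Let $D$ be admissible, and let $v$ be a compactly supported $n$-cocycle of $\overline\cL\otimes\Sg$ on $U$, with class $c\in M_D(G)$. Then $v$ can be represented by a sequence of closed forms $v_\nu$, and in the Hodge norms
\[
\lim\operatorname{dist}\bigl([v_\nu],F^pH_{s_\nu}\bigr)=\operatorname{dist}\bigl(c,\,e^{i\cN}F^pM_D(G)\bigr).
\]
\end{corollary}

\begin{proof}
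The obstruction to lifting $v$ to a compactly supported cocycle of $\cL\otimes\Sg$ lies in
\[
H_c^{n+1}(U,\mathfrak m\cL\otimes\Sg)=\mathfrak m\otimes_RH_c^{n+1}(U,\cL\otimes\Sg)=0 .
\]
The class $c$ is the reduction of $([v_\nu])\in M_D(\Psi_R)$, that is, $c=\lim\theta_{T_\nu}[v_\nu]$. The claim follows from Theorem \ref{thm:schmid}.
\end{proof}

\section{Proof of Theorems 1.1 and 1.2}

\subsection{The order of the small eigenvalues}

\begin{proposition}\label{prop:model}
There is $c>0$ with the following property. Let $V_\nu$ be the sum of the eigenspaces of $dd^*+d^*d$ on $X_\nu$ with eigenvalue less than $c$. For almost all $\nu$ there are isomorphisms of complexes
\[
\varphi_\nu:(V_\nu,d)\longrightarrow(E,\ T_\nu^{-1/2}d_1)
\]
such that $\varphi_\nu$ and $\varphi_\nu^{-1}$ are uniformly bounded. For a bounded sequence $u_\nu\in V_\nu$, the limit of $\varphi_\nu u_\nu$ is the class of $(u_\nu)$ in $H^*(\PP,\overline\cL)=E$.
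\end{proposition}

\begin{proof}
A finitely filtered complex of vector spaces is a direct sum of one-dimensional complexes and of complexes $\C\xrightarrow{\,1\,}\C$. A summand of the second kind which lowers the filtration by $r$ contributes to $d_r$. By (\ref{eq:E2}), the filtered complex $R\Gamma(\PP,\Psi)$ is therefore filtered quasi-isomorphic to $(E,d_1)$. Taking Rees complexes and using Theorem \ref{thm:sheaf}, we get an isomorphism
\begin{equation}\label{eq:global}
\Gamma(\PP,\cL)\cong(E\otimes R,\ \epsilon\,d_1)
\end{equation}
in the derived category of $R$-modules. Modulo $\mathfrak m$ it is the identification $H^*(\PP,\overline\cL)=E$.

The $L^2$ de Rham complex of $X_\nu$ is the orthogonal sum of the harmonic forms and of complexes $\C\xrightarrow{\sqrt\lambda}\C$, where $\lambda$ runs over the eigenvalues on coexact forms. Number these complexes by increasing $\lambda$. If the $j$-th value of $\lambda$ has limit $0$, then the first $j$ complexes give a direct summand of $\Gamma(\PP,\cL)$ which contributes $2j$ to $\dim E$. So only finitely many of the limits are $0$. Choose $c>0$ less than all the others.

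The bounded sequences in the $V_\nu$ form a complex $V$ of free $R$-modules of finite rank, whose differential vanishes modulo $\mathfrak m$. The Green operator contracts its orthogonal complement in $\Gamma(\PP,\cL)$. Thus (\ref{eq:global}) is represented by a map of complexes $V\to E\otimes R$. This map is an isomorphism modulo $\mathfrak m$, since both differentials vanish there. As $R$ is local, it is an isomorphism. Its components are the $\varphi_\nu$.
\end{proof}

\noindent This already shows that the small nonzero eigenvalues have order $1/T$. To find their bidegrees and their limits, we transport the structure of $V_\nu$ to $E$.

The space $V_\nu$ is stable under conjugation, the decomposition into types, the operator $L=\omega\wedge$ and its adjoint. It carries the pairing $Q(u,v)=\int u\wedge v$. The Lefschetz decomposition and the decomposition into types are orthogonal. For $u$ primitive of type $(p,q)$, with $m=p+q$ and $0\le r\le n-m$, we have
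\begin{equation}\label{eq:weil}
\|L^ru\|^2=\frac{r!}{(n-m-r)!}\;i^{p-q}(-1)^{m(m-1)/2}\,Q(u,L^{n-m}\overline u).
\end{equation}
Transport all this by $\varphi_\nu$ and take limits. We get on $E$ an inner product, a conjugation, an operator $L$, a pairing $Q$ and a Hodge filtration $F_\infty$. They satisfy the same relations, so the inner product is determined by the other four. We must show that these four do not depend on the sequence or on the ultrafilter.

The operator $L$ is cup product with $[\omega]$, since $\overline\cL$ is a differential module over the forms of $\PP$. The conjugation is that of $\Psi$, by the uniqueness of the isomorphism in Theorem \ref{thm:sheaf}.

\subsection{The pairing}
The support conditions (\ref{eq:perv}) show that $\Psi_A\otimes_A\Psi_A$ has no hypercohomology above degree $2n$. Put $\Omega=H^{2n}(\PP,\Psi_A\otimes_A\Psi_A)$. Then
\[
H^{2n}(\PP,\cL\otimes_R\cL)=\Omega\otimes_AR,\qquad H^{2n}(\PP,G\otimes G)=\Omega/\epsilon\,\Omega .
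\]
The product of $\Psi$, followed by integration over $X_s$, defines a map $\mathrm{tr}:\Omega\to\C[\epsilon,\epsilon^{-1}]$. The map $u\otimes v\mapsto(\int u_\nu\wedge v_\nu)$ defines a functional $\Omega\otimes_AR\to R$. The two agree after extension of scalars to $K$, because (\ref{eq:generic}) respects products and integrals. Hence $\mathrm{tr}$ takes values in $\C[\epsilon,\epsilon^{-1}]\cap R=A$, and the second functional is its $R$-linear extension.

It follows that $Q$ is the cup product $E\otimes E\to H^{2n}(\PP,G\otimes G)$, followed by $\mathrm{tr}$ modulo $\epsilon$. This is the Poincar\'e pairing of $E$, and it involves no choice.

\subsection{The Hodge filtration}
Write $F'=e^{i\cN}F$ on all the cohomology groups of $G$. We shall prove that $F_\infty=F'$ on $E$. Corollary \ref{cor:reduction} is the corresponding statement for $M_D(G)$. To pass from there to $E$, we let $D$ tend to a double hyperplane.

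Let $\Pi=\{g=0\}$ be a hyperplane transversal to the strata, and put $U_0=\PP\setminus\Pi$. Let $\{g_2=0\}$ be an admissible quadric. Then $D_t=\{g^2=tg_2\}$ is admissible for all small $t\ne0$. Over a given compact subset of $U_0$, and for small $t$, the double cover $\widetilde\PP_t=\{y^2=g^2-tg_2\}$ has a sheet close to $y=g$. This sheet trivializes $\Sg$. So a class $c\in H^n_c(U_0,G)$ gives, by extension by zero, classes $c_t\in M_{D_t}(G)$.

\begin{lemma}\label{lem:quadric}
If $c\in F'^pH^n_c(U_0,G)$, then $\operatorname{dist}(c_t,F'^pM_{D_t}(G))\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
By Saito's theory, each $M_{D_t}(\gr_k^W\Psi)$ is a variation of Hodge structure in $t$, with quasi-unipotent monodromy. Up to a constant factor, $c_t$ is the anti-invariant part of the image of $c$ under
\[
H^n_c(U_0,G)\longrightarrow H^n(\widetilde\PP_0,G)\longrightarrow H^n(\widetilde\PP_t,G).
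\]
The first map comes from the open embedding $y=g$, and the second is specialization. Both preserve $F$, when the last group has its limit Hodge filtration at $t=0$. Both commute with $\cN$. So $c_t$ is an invariant flat section which lies in the limit of $F'^p$.

The operator $\cN$ and the pairing of Theorem \ref{thm:schmid} are flat in $t$. Hence $(M_{D_t}(G),F')$ is a polarized variation of Hodge structure. Pass to a root of $t$ to make its monodromy unipotent. By the nilpotent orbit theorem, $F'^p$ extends to a subbundle of the canonical extension. Thus $c_t=a_t+t\,b_t$, where $a_t\in F'^p$ and $b_t$ is a holomorphic section of the canonical extension. By Theorem \ref{thm:schmid}, the Hodge norm of $b_t$ is bounded by a power of $\log(1/|t|)$.
\end{proof}

\noindent Let $E_0$ be the kernel of $L:E^n\to E^{n+2}$. By transversality, a nonzero multiple of $L$ factors through restriction to $\Pi$ and the Gysin map $H^n(\Pi,G)\to E^{n+2}$. The Gysin map is injective, because $H^{n+1}(U_0,G)=0$. Hence
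\begin{equation}\label{eq:prim}
E_0=\operatorname{Im}\bigl(H^n_c(U_0,G)\to E^n\bigr).
\end{equation}

\begin{lemma}\label{lem:cutoff}
Let $(z_\nu)$ be a cocycle of $\overline\cL$ with class $z\in E_0$. There is a hyperplane $\Pi$, transversal to the strata, with the following property. For every $\eta>0$ the class $z$ is represented by a cocycle $(z'_\nu)$ with compact support in $\PP\setminus\Pi$ and $\lim\|z'_\nu-z_\nu\|\le\eta$.
\end{lemma}

\begin{proof}
Start with any transversal hyperplane $\Pi_1$. By (\ref{eq:prim}) there is a global section $(y_\nu)$ of $\cL$ such that $z_\nu-dy_\nu\to0$ in $L^2$ on a neighbourhood $O$ of $\Pi_1$. Let $\mu$ be the weak limit on $\PP$ of the measures $(|y_\nu|^2+|dy_\nu|^2)\,dV_{X_\nu}$.

A hyperplane has real codimension two. So there are smooth functions $\chi_l$ on $\PP$, each equal to $1$ near $\Pi_1$, such that $\int_\PP(\chi_l^2+|d\chi_l|^2)\,dV\to0$. The unitary group is transitive on $\PP$. Hence the mean over unitary $\gamma$ of
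\[
J_l(\gamma)=\int(\chi_l^2+|d\chi_l|^2)\circ\gamma\;d\mu
\]
tends to $0$. By Fatou's lemma $\liminf_lJ_l(\gamma)=0$ for almost every $\gamma$. Choose such a $\gamma$ so close to the identity that $\Pi=\gamma^{-1}\Pi_1$ is transversal and lies in $O$.

For a suitable $l$, the forms $z_\nu-d((\chi_l\circ\gamma)\,y_\nu)$ are within $\eta$ of $z_\nu$ in the limit. They represent $z$, and they tend to $0$ in $L^2$ near $\Pi$. Multiplying them by a fixed function which vanishes near $\Pi$, and equals $1$ outside a small enough neighbourhood of $\Pi$, gives $z'_\nu$.
\end{proof}

\begin{proposition}\label{prop:filtration}
On $E$ one has $F_\infty=F'$.
\end{proposition}

\begin{proof}
We first treat $E_0$. Let $c\in F'^pE_0$ and $z\in F_\infty^{n-p+1}E_0$. We claim that $Q(c,z)=0$.

Represent $z$ by forms $z_\nu\in V_\nu$ whose components all have holomorphic degree at least $n-p+1$. Take $\Pi$ from Lemma \ref{lem:cutoff}. The map in (\ref{eq:prim}) is strict for $F$ and commutes with $\cN$, so $c$ lifts to $F'^pH_c^n(U_0,G)$. Represent the lift by a compactly supported cocycle $(v_\nu)$. Now fix $\eta\in(0,1)$ and take $(z'_\nu)$ from Lemma \ref{lem:cutoff}. Below, $C$ denotes constants independent of $\eta$ and $t$.

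For small $t$, the forms $v_\nu$ and $z'_\nu$ define anti-invariant forms on the double cover of $X_\nu$ branched along $D_t$. We give $\widetilde\PP_t$ the pull-back of $\omega$ plus a small multiple of an invariant K\"ahler form. We take the multiple so small that this metric lies between $\omega$ and $2\omega$ over the supports of $v$ and $z'$. By Corollary \ref{cor:reduction}, our forms differ from closed forms by terms tending to $0$ in $L^2$. Let $a_\nu$ and $b_\nu$ be their respective harmonic projections. Then
\[
\lim\int a_\nu\wedge b_\nu=2\,Q(c,z).
\]
Harmonic projection decreases norms and preserves types. Therefore
\[
\lim\|a_\nu\|\le C,\qquad\lim\|b_\nu\|\le C,\qquad\lim\operatorname{dist}(b_\nu,F^{n-p+1})\le C\eta .
\]
By Corollary \ref{cor:reduction} and Lemma \ref{lem:quadric}, we also have $\lim\operatorname{dist}(a_\nu,F^p)\le\eta$ when $t$ is small. Since $F^p$ and $F^{n-p+1}$ pair to zero, we get $|Q(c,z)|\le C\eta$. This proves the claim.

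In $E_0$ the annihilator of $F_\infty^{n-p+1}$ is $F_\infty^p$. So $F'^pE_0\subset F^p_\infty E_0$ for all $p$. To get equality, it suffices to know that both filtrations satisfy
\[
\dim F^pE_0+\dim F^{n-p+1}E_0=\dim E_0 .
\]
For $F_\infty$ this holds because it defines a Hodge structure of weight $n$. For $F'$ it is equivalent to the same identity for $F$. Write $E_0=\bigoplus_kE_{0,k}$, with $E_{0,k}$ pure of weight $n+k$. Then $F^pE_{0,k}$ and $F^{n+k-p+1}E_{0,k}$ have complementary dimensions. The isomorphism $\cN^{|k|}$ between $E_{0,k}$ and $E_{0,-k}$ matches the second space with $F^{n-p+1}E_{0,-k}$. Summing over $k$ gives the identity. Hence $F_\infty=F'$ on $E_0$.

Now let $u\in E^{n-j}$ be primitive, so that $L^{j+1}u=0$. Consider the family $X_s\times\mathbb{CP}^j$ in its Segre embedding. The induced metric is the product metric. The nearby cycles are the pull-back of $\Psi$, and the spaces corresponding to $V_\nu$ and $E$ are $V_\nu\otimes H^*(\mathbb{CP}^j)$ and $E\otimes H^*(\mathbb{CP}^j)$. These identifications are compatible, by the uniqueness in Theorem \ref{thm:sheaf}. If $\kappa$ is the K\"ahler class of $\mathbb{CP}^j$, then
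\[
\widehat u=\sum_{l=0}^j(-1)^lL^lu\otimes\kappa^{j-l}
\]
is primitive of middle degree for the product family. For either filtration, $u$ lies in step $p$ if and only if $\widehat u$ lies in step $p+j$. So the case already treated shows that $F_\infty=F'$ on all primitive classes. The Lefschetz decomposition is compatible with both filtrations, and the proposition follows.
\end{proof}

\subsection{Conclusion of proof of Theorem \ref{thm:B}}
The limit bigrading and the limit inner product on $E$ are now determined by $F'$, the real structure, $[\omega]$ and the Poincar\'e pairing, through (\ref{eq:weil}). Since $e^{i\cN}$ is an automorphism, $\dim E^{p,q}=e^{p,q}$.

By Proposition \ref{prop:model}, the operator $T_\nu(dd^*+d^*d)$ on the $(p,q)$-part of $V_\nu$ converges to $d_1d_1^*+d_1^*d_1$ on $E^{p,q}$. The remaining eigenvalues are at least $c$. The kernel of the limit has dimension at least $h^{p,q}$. Equality holds for all $p,q$, because $(E,d_1)$ has the Betti numbers of $X_\nu$.

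Thus both assertions of Theorem \ref{thm:B} hold along every ultrafilter on every sequence $s_\nu\to0$, and the limits in ii) are always the same. Hence they hold as $s\to0$.\hfill$\square$

\subsection{Conclusion of proof of Theorem \ref{thm:A}}
The Laplacian of $\dbar$ is half that of $d$. Its nonzero spectrum in bidegree $(p,q)$ is the union of its spectra on the $\dbar$-exact forms of bidegrees $(p,q)$ and $(p,q+1)$. We apply Theorem \ref{thm:B} and induct on $q$. On the $\dbar$-exact $(p,q)$-forms, a fixed number $b^{p,q}$ of eigenvalues are asymptotic to positive multiples of $1/T$, and the others stay away from $0$. Here
\[
b^{p,0}=0,\qquad b^{p,q}+b^{p,q+1}=e^{p,q}-h^{p,q}.
\]
The cohomology of $(\gr^p_FE,d_1)$ in degree $p+q$ has the dimension of $\gr^p_F$ of the limit mixed Hodge structure on $H^{p+q}(X_s)$, which is $h^{p,q}$. So the numbers $r^{p,q}$ obey the same recursion, and $b^{p,q}=r^{p,q}$.

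The best constant in i) is the inverse of the least eigenvalue of the Laplacian of $\dbar$ on exact forms. This proves i). In ii) we take the orthogonal complement, in $Z^{p,q}_{(2)}(X_s)$, of the span of the harmonic forms and of the first $r^{p,q}$ exact eigenforms. A subspace of smaller codimension contains a nonzero element $f$ of this span. For such an $f$ either there is no solution, or every solution has $\|u\|^2\ge c\,T\|f\|^2$.\hfill$\square$

\medskip
\noindent{\bf Remark:} The complex $\cL$ does not change if the metrics of the $X_s$ are replaced by uniformly equivalent ones. So Proposition \ref{prop:model}, and with it the number and the order of the small eigenvalues in each total degree, holds for all such metrics. When $\cX$ is smooth this includes the restrictions of any Riemannian metric on $\cX$.

\section{Proof of Theorem 1.3}

\noindent Choose $B$ so small that (\ref{eq:cone}) holds for all complexes that are weakly constructible for our stratification, and that $X_s\cap B$ is the Milnor fibre for small $s$. This choice does not depend on the sequence. Let $\beta_\nu$ be the infimum of the norms of closed forms on $X_\nu\cap B$ in the class $c(\tau_\nu)$.

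Let $a=(a_\nu)\in K$. If $a_\nu\beta_\nu$ is bounded, then $c\otimes a$ is represented by a cocycle of $\cL$ on $B$, and so lies in the image of $H^m(\cL_x)$. Conversely, a class in this image is represented by a cocycle of $\cL$ on $\overline B$, by (\ref{eq:cone}), and then $a_\nu\beta_\nu$ is bounded.

Decompose the filtered complex $\Psi_x$ into elementary summands, as in the proof of Proposition \ref{prop:model}. By Theorem \ref{thm:sheaf}, the image of $H^m(\cL_x)$ in $H^m(\Psi_x)\otimes K$ is
\[
\sum_l\operatorname{Im}\bigl(H^m((W_l\Psi)_x)\to H^m(\Psi_x)\bigr)\otimes\epsilon^lR .
\]
It contains $c\otimes a$ if and only if $a\in\epsilon^kR$. Hence $T_\nu^{-k/2}\beta_\nu$ has a finite nonzero limit. As the sequence and the ultrafilter are arbitrary, the theorem follows.\hfill$\square$

\section{An application to isolated singularities}

\noindent When the singularities are isolated, the small eigenvalues are counted by a single topological invariant. We write $IH^*$ for intersection cohomology.

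\begin{corollary}
Suppose that $\cX\to\mathbb D$ is smooth outside finitely many points of $X_0$. Put
\[
\delta=\dim IH^{n-1}(X_0)-\dim H^{n-1}(X_s).
\]
Nonzero eigenvalues of the Hodge Laplacian tend to $0$ only in the degrees $n-1$, $n$ and $n+1$, where there are $\delta$, $2\delta$ and $\delta$ of them. The $\dbar$-exact forms on $X_s$ have primitives with an $L^2$ estimate uniform in $s$, in all bidegrees, if and only if $\delta=0$.
\end{corollary}

\begin{proof}
The complex $G$ is semisimple, and on $X_0$ it is the constant sheaf outside a finite set. So it is the sum of the intersection complex of $X_0$, which lies in $\gr^W_0$, and of complexes supported at points, which contribute only to $E^n$. The differential $d_1$ raises the degree and lowers the index of $W$. Hence it can be nonzero only on $E^{n-1}=IH^{n-1}(X_0)$ and on $E^n$. Its cohomology has the dimensions of $H^*(X_s)$. So its rank on $E^{n-1}$ is $\delta$, and by Poincar\'e duality its rank on $E^n$ is also $\delta$. Now apply Theorems \ref{thm:A} and \ref{thm:B}.
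\end{proof}

\noindent{\bf Remarks:} a) Consider the quadrics $z_1^2+\dots+z_4^2=s\,z_0^2$ in $\mathbb{CP}^4$. The cone $X_0$ has a small resolution with second Betti number $2$. Thus $\delta=1$, and $IH^2$ and $IH^4$ have types $(1,1)$ and $(2,2)$. The only nonzero ranks are $r^{1,2}=r^{2,2}=1$. So the logarithm in Theorem \ref{thm:A} is needed in the bidegrees $(1,2)$ and $(2,2)$ and in no others, although $X_0$ is irreducible and normal.

\smallskip
\noindent b) Suppose only that $X_0$ is generically reduced. The summands of $G$ with $n$-dimensional support are then the intersection complexes of the irreducible components of $X_0$. The other summands have no cohomology in degree $0$. So $e^{0,0}$ is the number of components. For such projective families, the case $p=q=0$ of Theorem \ref{thm:B} recovers the order of decay found in \cite{DY,Cao} and identifies the leading constants.

\end{document}
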